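\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\res}{\lfloor}
\DeclareMathOperator{\set}{set}

\begin{document}
\title{An elliptic Plateau problem with no size minimizing current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
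We construct a real analytic elliptic integrand for two-dimensional surfaces in \(\R^n\), and a real analytic Jordan curve, for which no integral current minimizes size. The solutions of the corresponding Reifenberg problem support no integral current bounded by the curve, and the dimension of their singular sets can be made as close to two as we wish. Both conclusions persist under all small perturbations of the integrand and of the curve.
\end{abstract}

\maketitle

\section*{Introduction}

In 1960 Federer and Fleming \cite{FF} minimized mass among integral currents, and Reifenberg \cite{R} minimized Hausdorff measure among compact sets which span a boundary in the sense of \v{C}ech homology. Between the two lies the problem of \emph{size}: minimize the measure of the set which carries an integral current, ignoring multiplicity. Size describes soap films better than mass does, but it gives no compactness. Morgan \cite{Mo} solved the problem for hypersurfaces whose boundary lies on the frontier of a convex set, and De Pauw and Hardt \cite{DPH} solved problems which approximate it. The infimum agrees with Reifenberg's \cite{DP,FFL}. Whether it is attained is recorded as open in \cite{Da1,Da2,FFL}.

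Reifenberg's problem has meanwhile been solved in great generality. Fang \cite{Fa} allowed arbitrary coefficients. Harrison and Pugh treated cohomological spanning conditions, first for H\"older densities \cite{HP1} and then for Almgren's elliptic integrands \cite{HP2}; see also \cite{FK,DDG}. For smooth elliptic integrands, Almgren \cite{A1,A2} proved that minimizers are regular outside a closed null set. Two questions remain. Is a minimizer regular enough to support a current, which would then minimize size? Is its singular set, as for soap films \cite{T}, of codimension at least one? We show that for elliptic integrands both answers are negative, and that neither analytic nor generic data restore them.

An \emph{\textbf{integrand}} is a continuous function \(f>0\) on \(\R^n\times\Gr(2,n)\). For a rectifiable set \(S\) put \(\F(S)=\int_S f(z,T_zS)\,d\Ha^2\). The \emph{\textbf{\(f\)-size}} \(\F(T)\) of an integral current \(T\) is \(\F(\set T)\), where \(\set T\) is the set on which its multiplicity is non-zero. An integrand independent of \(z\) is \emph{\textbf{elliptic}} \cite{A2} if there is \(c>0\) with
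\[ \F(Z)-\F(\Delta)\ge c\,(\Ha^2(Z)-\Ha^2(\Delta)) \]
whenever \(\Delta\) is a flat disk and \(Z\supset\p\Delta\) is a compact rectifiable set with no Lipschitz retraction onto \(\p\Delta\). A \emph{\textbf{surface spanning}} an oriented Jordan curve \(A\) is a compact rectifiable set \(X\supset A\) of finite \(\Ha^2\) measure such that \(A\) is null-homologous over \(\Z\) in every neighborhood of \(X\).\footnote{In the language of \cite{HP1}, \(X\) has coboundary \(\supset H^1(A;\mathbb{Q}/\Z)\setminus\{0\}\).} For elliptic \(f\), minimizing surfaces exist by the results quoted above.

\begin{thm*}
For every \(s<2\) there exist \(n\), a real analytic elliptic integrand \(f_0\) on \(\Gr(2,n)\), a real analytic Jordan curve \(A_0\subset\R^n\), and \(\e>0\) with the following property. Let \(f\) be any integrand with \(\sup|f-f_0|<\e\), and let \(A\) be any smooth Jordan curve within \(\e\) of \(A_0\) in the \(C^1\) norm. Then:
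\begin{enumerate}[(a)]
\item The infimum of \(f\)-size among integral currents with boundary \(A\) is not attained. Along every minimizing sequence the mass tends to infinity.
\item If \(X_0\) minimizes \(\F\) among surfaces spanning \(A\), then \(X_0\) supports no integral current with boundary \(A\). Moreover, the points of \(X_0\setminus A\) at which \(X_0\) has upper density at least \(2\) form a set of Hausdorff dimension at least \(s\).
\end{enumerate}
\end{thm*}

Remarks:
\begin{itemize}
\item By (b), \(X_0\) is not a Lipschitz neighborhood retract. So the passage from Lipschitz chains to \v{C}ech theory in the elliptic existence theorems cannot be avoided.
\item The points in (b) are singular. Hence ``measure zero'' in Almgren's theorem cannot be replaced by a dimension bound valid for all elliptic integrands and codimensions, even for generic data.
\item For quasiconvex non-parametric integrals, the singular set has dimension less than that of the domain \cite{KM,DKMS}, and Guerra and Tione \cite{GT} recently found a singular minimizer in two variables. Liu \cite{L} obtains fractal singular sets for mass minimizers in specially built Riemannian metrics. The singularities here require no tuning of the data.
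\item The number \(n\) is large and depends on \(s\), and \(f_0\) is far from constant. The theorem does not decide the size problem for Euclidean area.
\end{itemize}

Several tools are borrowed. Building an integrand around the gradient image of a singular map, with the help of null Lagrangians, is the method of \v{S}ver\'ak and Yan \cite{SY}; see also \cite{MS}. Vortices which leave vertical circles in a graph appear in \cite{AD}. Our Lipschitz approximation by way of \(BV\) functions is a variant, for size, of the one in \cite{DLS}. We also use Nash's corrugations, Smale's solenoid, and the mapping telescope of a covering of the circle.

The proof has four steps.
\begin{enumerate}[1.]
\item We build a self-similar Lipschitz graph, singular on a Cantor set, and an integrand which forces every almost minimizer to follow it.
\item A weaker term in the integrand makes the graph emit closely spaced circles, which we call pins. They lie on mapping telescopes running into the Cantor set.
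\item An almost minimizer must join the pins along these telescopes. This multiplies its multiplicity by a large factor at each scale.
\item Errors decrease from each scale to the next. The argument therefore repeats at all scales, and tolerates perturbation.
\end{enumerate}

Section \ref{s1} collects general facts. Sections \ref{s2} and \ref{s3} define the model and the integrand. Section \ref{s4} describes almost minimizers at unit scale, and Section \ref{s5} passes to smaller scales.

\section*{Notation}
\begin{itemize}
\item \(D(a,r)\) is an open disk in \(\R^2\), and \(D_r=D(0,r)\);
\item integral currents have compact support, \(\M\) is mass, and the \emph{size} of \(T\) is the measure of \(\set T\);
\item \(\tau\) is a simple \(2\)-vector, in integrals the unit tangent \(2\)-vector, and integrands are extended to be even and \(1\)-homogeneous in \(\tau\);
\item \(|\pp\tau|\) is the norm of the image of \(\tau\) under a linear map \(\pp\);
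\item \(|da\wedge db|=\sum_{i,j}|(da_i\wedge db_j)(\tau)|\) for vector valued maps \(a,b\);
\item \(\int_\Sigma|da|\) is the \(\Ha^1\) integral over \(\Sigma\) of the norm of the tangential derivative of \(a\);
\item \(\omega_0=dx_1\wedge dx_2\);
\item \(\chi\) is a smooth non-increasing function, equal to \(1\) on \((-\infty,2]\) and to \(0\) on \([3,\infty)\).
\end{itemize}

\section{Integrands and currents}\label{s1}

\subsection{A class of elliptic integrands}

Let \(\mathcal C\) be the smallest class of functions of \(\tau\) which contains \(|(a\wedge b)(\tau)|\) for all covectors \(a,b\), and is closed under sums and finite-valued pointwise suprema. It contains \(|\pp\tau|\) for every linear \(\pp\).

\begin{lem}\label{analytic}
Every integrand in \(\mathcal C\) is a uniform limit of real analytic elliptic integrands.
\end{lem}

\begin{proof}
Let \(\Delta\) and \(Z\) be as in the definition of ellipticity. We claim \(\F(Z)\ge\F(\Delta)\) for all \(f\in\mathcal C\). Suppose \(f=|a\wedge b|\) does not vanish on \(\Delta\). Then the image of \(Z\) under the linear map \((a,b)\) contains that of \(\Delta\), since radial projection from a missed point would retract \(Z\) onto \(\p\Delta\). This proves the claim for such \(f\). It passes to sums, and also to suprema because \(\Delta\) has only one tangent plane.

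The inequality is also preserved by averaging over rotations \(g\in SO(n)\). Average against the probability density proportional to \((n+\operatorname{tr}g)^i\), add the constant \(1/i\), and let \(i\to\infty\).
\end{proof}

\begin{lem}\label{forms}
Given \(c>0\), the function \(\max\{|(\omega_0+\omega)(\tau)|,\,c|\tau|\}\) lies in \(\mathcal C\) for all sufficiently small constant \(2\)-forms \(\omega\).
\end{lem}

\begin{proof}
Write \(\omega=\frac1m\sum_{i=1}^m a_i\wedge b_i\) with \(a_i,b_i\) small. The \(2m\) simple forms \((dx_1+a_i)\wedge(dx_2+b_i)\) and \((dx_1-a_i)\wedge(dx_2-b_i)\) have mean \(\omega_0+\omega\) and lie within \(c/4\) of \(\omega_0\). Let \(g\in\mathcal C\) be the mean of their absolute values. If \(|\omega_0(\tau)|\ge c|\tau|/2\), all the forms have the same sign on \(\tau\), so \(g(\tau)=|(\omega_0+\omega)(\tau)|\). Otherwise both of these numbers are at most \(c|\tau|\). Our function is therefore \(\max\{g(\tau),c|\tau|\}\).
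\end{proof}

\subsection{Slices}

\begin{lem}\label{pieces}
An integral \(1\)-cycle \(Z\) is a countable sum of integral cycles \(Z_i\), carried by disjoint connected sets \(\Sigma_i\) whose union is \(\set Z\) up to a null set. For Lipschitz \(g\) we have \(\operatorname{diam}g(\Sigma_i)\le\int_{\Sigma_i}|dg|\). In particular \(Z\) bounds an integral current of size at most \(\Ha^1(\set Z)^2\), lying within \(\Ha^1(\set Z)\) of its support.
\end{lem}

\begin{proof}
By \cite[4.2.25]{Fe}, \(Z\) is a sum of closed Lipschitz curves whose lengths add up to \(\M(Z)\). Group them by the equivalence relation generated by intersection. The diameter bound follows from connectedness and the area formula. Finally, cone each \(Z_i\) from a point of \(\Sigma_i\).
\end{proof}

\begin{lem}[Height functions]\label{height}
Let \(T\) be an integral \(2\)-current, \(S=\set T\), and let \(X:\R^n\to\R^2\) and \(g:\R^n\to[a,b]\) be Lipschitz. Suppose that \(X_\#T=D_2\) and that \(X(\operatorname{spt}\p T)\cap D_2\) is finite. Then there is \(\hat g\in BV(D_2;[a,b])\) such that:
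\begin{enumerate}[(a)]
\item \(\hat g(x)=g(z)\) for almost every \(x\) with \(S\cap X^{-1}(x)=\{z\}\);
\item \(|d\varphi\wedge D\hat g|\le X_\#\big(|d(\varphi\circ X)\wedge dg|\,\Ha^2\res S\big)\) as measures, for every \(C^1\) function \(\varphi\).
\end{enumerate}
\end{lem}

\begin{proof}
For almost every \(t\), the current \(X_\#(T\res\{g>t\})\) is an integer valued \(BV\) function \(m_t\). Its jump set in \(D_2\) lies in \(X(S\cap\{g=t\})\) up to a null set, and hence so does the reduced boundary of \(\{m_t\ge1\}\). Put \(\hat g=a+\int_a^b 1_{\{m_t\ge1\}}\,dt\). The area and coarea formulas give (b). In (a), the single sheet has multiplicity one, so \(m_t(x)=1_{\{g(z)>t\}}\).
\end{proof}

We shall combine this with the standard \emph{\textbf{Lipschitz truncation}} by the maximal function. If \(\Omega\) is a smooth bounded domain and \(|D\hat g|\le a\,dx+\mu\) in \(\Omega\), then \(\hat g\) agrees with a \(C_\Omega a\)-Lipschitz function outside a set of measure \(C_\Omega\,\mu(\Omega)/a\).

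\subsection{Surfaces and currents}

The next lemma is a form of the equality of infima in \cite{DP,FFL}.

\begin{lem}\label{approx}
Let \(A\) be a smooth Jordan curve. Let \(S\) be a surface spanning \(A\), or let \(S=\set T'\) for an integral current \(T'\) with boundary \(A\). For every \(\e>0\) there is a surface \(X\) spanning \(A\) which supports an integral current with boundary \(A\) and satisfies \(\Ha^2(X\setminus S)\le C(n)\e\).
\end{lem}

\begin{proof}
By Vitali's theorem there is a disjoint union \(Q\) of \(A\) and finitely many \(1\)-Lipschitz \(C^1\) graphs over closed round disks, such that \(\Ha^2(Q\setminus S)<\e\) and the measure of \(S\) (or the mass of \(T'\)) outside \(Q\) is less than \(\e\). Write \(Q_\mu\) for the open \(\mu\)-neighborhood of \(Q\). For small \(\mu\) there is a \(C(n)\)-Lipschitz map \(r\) of \(\R^n\) which retracts \(Q_{3\mu}\) onto \(Q\).

Take a cubical grid much finer than \(\mu\). We claim that \(A\) bounds an integral current in \(Q_{3\mu}\cup P\), for a finite \(2\)-complex \(P\) of the grid with \(\Ha^2(P)\le C(n)\e\). For a current, apply the deformation theorem \cite[4.2.9]{Fe} to \(T'\res Q_\mu^c\), with \(\mu\) generic.

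For a surface, the Federer--Fleming projection \cite[Proposition 3.1]{DS} preserves cubes and takes \(S\setminus Q_\mu\) into the \(2\)-skeleton, multiplying its measure by at most \(C(n)\). Project the partly covered faces onto their edges, and let \(P\) consist of the covered faces and the edges which meet the image. Then \(A\) bounds in every neighborhood of the polyhedron formed by \(P\) and the cubes meeting \(Q_{2\mu}\). So it bounds a Lipschitz chain in that polyhedron.

In both cases take \(X=Q\cup r(P)\).
\end{proof}

\section{The model}\label{s2}

\subsection{Self-similar functions}

For small rational \(\lambda<1/100\) there are \(k\ge\lambda^{-2}/1000\) maps \(\phi_j(x)=c_j+\lambda x\) of the plane, with \(c_1=0\), such that the disks \(\phi_j(\bar D_3)\) are disjoint, lie in \(D_{1/2}\), and miss the \(x_1\)-axis when \(j\ge2\). Note that \(k\lambda^2<1\). Given \(0<s<2\), fix \(\lambda\) and an integer \(q\) with
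\begin{equation}\label{geom}
k(\lambda/2)^s>1,\qquad q\ge8\lambda^{-2}.
\end{equation}
Let \(\Lambda\) be the Cantor set generated by the \(\phi_j\).

A real parameter \(\alpha\) will record which disk we are in. The maps \(\psi_j(\alpha)=(\alpha+3j)/(3k+3)\) take \([-1,1]\) to disjoint subintervals of \((0,1)\). For a word \(I=j_1\dots j_i\), possibly empty, put \(\phi_I=\phi_{j_1}\circ\dots\circ\phi_{j_i}\) and \(\psi_I=\psi_{j_i}\circ\dots\circ\psi_{j_1}\).

Let \(W=D_3\setminus\bigcup_j\phi_j(\bar D_2)\). Two distinct sets \(\phi_I(W)\) meet only if one word is the other followed by one letter. If \(g(x,\alpha)\) vanishes for \(x\) outside a compact subset of \(W\), define
\[ [g]_\alpha(x)=\sum_I\lambda^{|I|}\,g(\phi_I^{-1}x,\psi_I\alpha),\qquad x\in\bar D_2,\quad|\alpha|\le1. \]
Then \([g]_\alpha\circ\phi_j=\lambda[g]_{\psi_j\alpha}\). If \(g\) is smooth, \([g]_\alpha\) is Lipschitz, and smooth outside \(\Lambda\).

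For \(p=(x,\alpha)\) with \(x\in\phi_I(W)\cap\bar D_2\), call \(p'=(\phi_I^{-1}x,\psi_I\alpha)\) the \emph{\textbf{local coordinate}} of \(p\). For smooth \(g\),
\begin{equation}\label{local}
D[g]_\alpha(x)=\Phi_g(p')\quad\text{with \(\Phi_g\) smooth and independent of \(I\).}
\end{equation}
Indeed, let \(b_j\) be smooth, equal to \(1\) on \(\psi_j[-1,1]\) and to \(0\) on the other such intervals. We may take
\[ \Phi_g(x,\alpha)=Dg(x,\alpha)+\sum_jDg(\phi_j^{-1}x,\psi_j\alpha)+\sum_jb_j(\alpha)\,Dg(\phi_jx,\psi_j^{-1}\alpha). \]
The last sum vanishes for \(|x|\le2\), as it must when \(I\) is empty.

Cover \(\bar D_{5/2}\setminus\bigcup_j\phi_j(D_{5/2})\) by finitely many disks \(D(z,r)\) centered in it. Take \(r\) so small that \(\bar D(z,5r)\subset W\) and, for each \(z\), the disks \(\phi_I\bar D(z,5r)\) are disjoint. We call the disks \(\phi_ID(z,r)\) \emph{\textbf{charts}}. They cover \(\bar D_2\setminus\Lambda\).

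\subsection{The telescope and its pins}

Let \(\vartheta:\R\to[0,\pi/2]\) be smooth, supported in \((1/8,1/2)\), and equal to \(\pi/2\) exactly at \(1/4\). For \(\frac52\lambda\le t\le\frac52\) define an embedded circle in \(\CC^2\) by
\[ \gamma_t(\varphi)=\begin{cases}
\big(t\cos\vartheta(t)\,e^{i\varphi},\ t\sin\vartheta(t)\,e^{iq\varphi}\big),&t>1/4,\\
\big(t\cos\vartheta(t)\,e^{i\varphi},\ t\sin\vartheta(t)\,e^{i\varphi}\big),&t\le1/4.
\end{cases} \]
Place \(\gamma_t\) over the point \(te_1\), in the space \(\R^2\times\CC^2\) with coordinates \((x,v)\). These circles sweep out a tube, whose outer part wraps \(q\) times around the \emph{\textbf{junction}} \(\gamma_{1/4}\). Take its images under all maps \((x,v)\mapsto(\phi_Ix,\lambda^{|I|}v)\). The tube with word \(I\) continues into the tube with word \(I1\), and the tubes are otherwise disjoint. The \emph{\textbf{telescope}} \(Y\) is the part of their union over \(\bar D_1\). It has finite area.

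Constants which depend only on the choices made so far are written \(C_*\). We shall now use parameters
\begin{equation}\label{order}
\delta,\quad\rho,\quad1/J,\quad\zeta,\quad1/l,\quad1/\kappa,\quad1/\kappa',\quad r_0,\quad1/\sigma,\quad\beta,\quad\eta,\quad\e_0,
\end{equation}
each of which is taken sufficiently small in terms of those before it. In particular \(\rho\le\delta^2\). Constants \(C_0\) may depend on the parameters up to \(r_0\), and constants \(C\) on those up to \(\beta\). The symbols \(O\) and \(o\) refer to \(\eta\to0\).

Take \(J\) so that \(J/4\) and \(\frac52\lambda J\) are integers. The \emph{\textbf{pins}} are the circles \(\gamma_t\) with \(Jt\in\Z+\frac12\), and their images in all the tubes. Summing over these \(t\), put
\[ V=\Big[\sum_t\chi\big(300J|x-te_1|\big)\,\gamma_t\big(\arg(x-te_1)\big)\Big]. \]
This map has a vortex under each pin, and its graph has finite area. Let \(V_0\) be the map obtained by multiplying each term of the sum by \(1-\chi(3|x-te_1|/r_0)\). It comes from a smooth \(g\), and differs from \(V\) only in the \emph{\textbf{cores}} \(\phi_ID(te_1,r_0)\). Over such a core its graph has area at most \(C_*\lambda^{2|I|}\).

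Let \(V_1\) equal \(V\) in the cores with \(|I|\le l\), and \(V_0\) elsewhere. The graph of \(V_1\) over \(D_1\) is an integral current. Its boundary is \(\p D_1\times\{0\}\) minus the sum of the pins in \(Y\) with \(|I|\le l\). Put
\[ \mathfrak a_0=\Ha^2(\text{graph of \(V\) over }D_1),\qquad \mathfrak a=\mathfrak a_0+\Ha^2(Y). \]

\subsection{The graph}

Let \(u_\alpha:\bar D_2\to\R^N\) be \(\zeta\) times the map with the following components, where \(z\) runs over the centers chosen above:
\begin{enumerate}[(i)]
\item \([\chi(|x-z|/r)\,(x-z)]_\alpha\);
\item \([\chi(|x-z|/r-2)\,m(x,\alpha)]_\alpha\), for each monomial \(m\) of degree at most \(3\) in \(x_1,x_2,\alpha\);
\item \([\chi(|x-z|/r)\,e^{i\kappa x_1}]_\alpha\) and \([\chi(|x-z|/r)\,e^{i\kappa x_2}]_\alpha\);
\item \([\chi_0(|x|)\,e^{i\kappa'|x|}]_\alpha\), where \(\chi_0\ge0\) is smooth, supported in \((1/2,1)\), and equal to \(1\) on \([0.55,0.95]\);
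\item \(V_0\).
\end{enumerate}
The number \(N\) does not depend on the parameters \eqref{order}. We have \(|u_\alpha|\le C_*\zeta\lambda^{|I|}\) on \(\phi_I(D_3)\), so \(|u_\alpha|\le\rho/2\). Also \(|Du_\alpha\,e|\ge\zeta\kappa\) for all unit vectors \(e\).

Our ambient space is \(\R^n=\R^2\times\R^N\times\CC^2\), with coordinates \((x,u,v)\). We write \(y=(x,u)\) and \(\pp(x,u,v)=(x,v)\), and place \(Y\) in \(\{u=0\}\). Let \(L\) be the linear map which extracts the components (v), so that \(Lu_\alpha=V_0\), and put \(\tilde v=v-Lu\). Let \(\Gamma_\alpha\) be the graph of \((u_\alpha,0)\) over \(\p D_1\). It is a smooth Jordan curve.

\section{The integrand}\label{s3}

\subsection{Supporting inequalities}

For \(p=(x,\alpha)\) with \(x\in\bar D_2\setminus\Lambda\), put \(P_p=Du_\alpha(x)\), and let \(K\) be the bounded set of all these matrices. Let \(T_p\) be the span of the three partial derivatives of \(p\mapsto P_p\), and \(\Pi_p\) the orthogonal projection onto \(T_p^\perp\).

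\begin{lem}\label{support}
For each chart there are a linear combination \(Q\) of \(2\times2\) minors, and linear functionals \(\ell_{p,e}\) on \(\R^N\), depending smoothly on \(p\) over the chart and on a unit vector \(e\), such that for all \(P\in K\)
\[ |P-P_p|^2+|\Pi_p(P-P_p)|\le\min\big\{\ell_{p,e}\big((P-P_p)e\big),\ Q(P-P_p)\big\}. \]
Their coefficients are bounded by \(C_0\).
\end{lem}

\begin{proof}
Let the chart be \(\phi_ID(z,r)\), and let \(P=P_{\tilde p}\). Let \(\zeta H\) be the block of \(P_p-P\) which belongs to the component (i) with center \(z\). Since \(\chi\) is non-increasing, \(H\) is symmetric and positive semidefinite. Thus \(e\cdot He\ge0\) and \(\det H\ge0\). Both equal \(1\) unless \(\tilde p\) lies over some disk \(\phi_{\tilde I}D(z,4r)\).

Suppose it does, and let \(\tilde p'\) be its local coordinate there. By \eqref{local} and Taylor's theorem, the left side is at most \(C_0|\tilde p'-p'|^2\). On these disks the components (ii) give all cubic polynomials of the local coordinate. If \(a\) denotes the component of \(\tilde p'-p'\) in the direction \(e\), the cubic \(a|\tilde p'-p'|^2-\frac23a^3\) has derivative \(|\tilde p'-p'|^2\) in that direction. This gives \(\ell^0\) with \(\ell^0((P-P_p)e)=|\tilde p'-p'|^2\). The determinants of the blocks belonging to \((\frac12(x_1^2-x_2^2),x_1x_2)\) and \((\alpha x_1,\alpha x_2)\) likewise give \(Q^0\) with \(Q^0(P-P_p)=|\tilde p'-p'|^2\).

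Take large multiples of \(\ell^0\) and \(Q^0\), and add still larger multiples of \(e\cdot He\) and \(\det H\).
\end{proof}

We next choose a weight which falls steeply as one moves inward across certain annuli. Put \(w(t)=1+\chi_0(t)e^{\sigma t}\) and \(w_p=1+\sum_I(w(|\phi_I^{-1}x|)-1)\). This is a smooth function of the local coordinate. The two cases in the last proof therefore show that \(|w_p-w_{\tilde p}|\le C|P_p-P_{\tilde p}|\).

Let \(h(P)\) be the supremum of \(0\) and of the expressions
\begin{gather}
|\Pi_p(P-P_p)|+|P-P_p|^2-\ell_{p,e}\big((P-P_p)e\big),\label{h1}\\
w_p\,|\Pi_p(P-P_p)|-(1+\max w)\,Q(P-P_p),\label{h2}
\end{gather}
over all charts, \(p\) and \(e\). It vanishes on \(K\).

\subsection{Definition of the integrand}

For a matrix \(P\) let \(\tau_P=(e_1,Pe_1)\wedge(e_2,Pe_2)\). Fix \(c>0\) with \(c|\tau_P|\le1/2\) on \(K\). Every affine function of \(P\) and its minors has the form \(\omega(\tau_P)\). So there is a bounded set \(\mathcal W\ni0\) of constant \(2\)-forms in the variables \(y\) with \(h(P)=\sup_{\mathcal W}\omega(\tau_P)\) for \(|P|\le2/c\). Define
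\[ f_1(\tau)=\max\Big\{c|y\tau|,\ \sup_{\omega\in\mathcal W}|(\omega_0+\beta\omega)(\tau)|\Big\},\qquad
f_2(\tau)=|\pp\tau|+|du\wedge d\tilde v|,\qquad f_*=f_1+\eta f_2. \]
The corresponding functionals are \(\F_1\), \(\F_2\) and \(\F_*\). Observe that
\begin{equation}\label{vertical}
y\tau=0\quad\Longrightarrow\quad f_*(\tau)=\eta\,\big(|\pp\tau|+|du\wedge dv|\big)\le C_*\eta|\tau|.
\end{equation}
It follows that \(f_*\) is positive. It is continuous, and lies in \(\mathcal C\) by Lemma \ref{forms}.

\begin{lem}\label{upper}
For all \(\tilde p\) and all matrices \(Z\), we have \(f_1(\tau_{P_{\tilde p}+Z})\le1+C_0\beta\,w_{\tilde p}|Z|+C|Z|^2\).
\end{lem}

\begin{proof}
As the left side grows quadratically, we may assume that \(Z\) is small. It then equals \(1+\beta h(P_{\tilde p}+Z)\). Put \(d=|P_{\tilde p}-P_p|\). By Lemma \ref{support}, \eqref{h1} is at most \(C_0|Z|+|Z|^2\), and \eqref{h2} is at most
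\[ -d^2+w_p|Z|+Cd|Z|+C|Z|^2\le w_{\tilde p}|Z|+C|Z|^2. \qedhere \]
\end{proof}

\subsection{Comparison currents}

Let \(|\alpha|\le1\) and \(\theta\in\Z\). We define an integral current \(M_{\alpha,\theta}\) with boundary \(\Gamma_\alpha+\theta\gamma_1\).

Begin with the graph of \((u_\alpha,V_1)\) over \(D_1\). Its inner boundary circles are translates of pins in the \(u\)-direction; join each to its pin by a straight cylinder. Add the tubes of \(Y\) with \(|I|\le l\). Their multiplicity starts at \(\theta\) on \(\gamma_1\), and at \(0\) on the other free outer ends. Moving inward, it increases by one at each pin and is multiplied by \(q\) at each junction. Close the inner ends of the tubes with \(|I|=l\) by flat disks.

\begin{lem}\label{model}
\(\F_*(M_{\alpha,\theta})\le\pi+\eta(\mathfrak a+\delta/4)\).
\end{lem}

\begin{proof}
On the graph \(f_1=|\omega_0|\), and elsewhere \(y\tau=0\). So \(\F_1=\pi\). The tubes contribute at most \(\Ha^2(Y)\) to \(\F_2\), the cylinders \(C_*J\zeta\), and the flat disks \(C_*(k\lambda^2)^l\). On the graph, \(|\pp\tau|\) contributes at most \(\mathfrak a_0+C_*J(k\lambda^2)^l\).

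On the graph, \(\tilde v\) vanishes outside the cores. On a core of radius \(r_0\) we have \(\int|D\tilde v|\le C_*r_0\) and \(|Du_\alpha|\le C_*(\zeta/r_0+\kappa')\), and the other cores are similar to these. So \(|du\wedge d\tilde v|\) contributes at most \(C_*J(\zeta+\kappa'r_0)\).
\end{proof}

\section{Admissible currents}\label{s4}

\subsection{Linear estimates}

Fix \(\alpha\). For Lipschitz \(\xi:D_2\to\R^N\) write \(\E\xi(x)=\Pi_{(x,\alpha)}D\xi(x)\). Let \(\mathcal K\) be the span of the constants and of
\[ \p_1u_\alpha,\qquad\p_2u_\alpha,\qquad u_\alpha-Du_\alpha\,x,\qquad\p_\alpha u_\alpha. \]
These are the variations of the graph under homotheties and changes of \(\alpha\), and \(\E\) annihilates them.

\begin{lem}\label{linear}\mbox{}
\begin{enumerate}[(a)]
\item If \(U\) is a round annulus with closure in \(D_2\setminus\Lambda\), then \(\int_{\p U}|\xi|\le C_0\int_U(|\xi|+|\E\xi|)\). The constant depends on \(U\), and is uniform on compact families of annuli.
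\item Let \(D\subset D_2\) be a disk in a chart, and \(U\) an inscribed square. There is \(\xi_0\in\mathcal K\) with \(\int_U|\xi-\xi_0|\le C_0\int_D|\E\xi|\), the constant depending on \(D\).
\end{enumerate}
\end{lem}

\begin{proof}
Work in the local coordinates of a chart, and ignore the factor \(\zeta\). Let \(\xi^R\) consist of the five components which belong to \(x_1^2\), \(x_1x_2\), \(x_2^2\), \(\alpha x_1\) and \(\alpha x_2\). For a unit vector \(\nu\), let \(\xi^\nu\) be the pair of combinations which belong to \(\frac12(\nu\cdot x)^2\) and \(\alpha\,\nu\cdot x\). The values of \(\xi^\nu\) for three non-parallel \(\nu\) determine \(\xi^R\).

If \(Z=(a\cdot\p_x+b\,\p_\alpha)P_p\in T_p\), the two corresponding rows of \(Z\) are \((\nu\cdot a)\nu\) and \(b\nu\). They vanish on a unit vector \(e\perp\nu\). By polarization, \((Ze)^R\) determines \(a\) and \(b\). Hence, for a smooth matrix function \(B\),
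\begin{equation}\label{lines}
|\p_e\xi^\nu|+|\p_e\xi-B(x,e)\,\p_e\xi^R|\le C_0|\E\xi|.
\end{equation}

For (a), draw from each \(x\in\p U\) three short segments into \(U\), at angles \(0\) and \(\pm\pi/6\) to the normal. The first term of \eqref{lines} bounds \(|\xi^R(x)|\) by \(C_0\) times the integral of \(|\xi|+|\E\xi|\) over these segments. The second does the same for \(|\xi(x)-B\xi^R(x)|\). Now integrate over \(x\).

For (b), let \(\mathbb A\xi^R\) be the component of \(D\xi^R\) orthogonal to \(\{Z^R:Z\in T_p\}\). This operator has constant coefficients, and \(|\mathbb A\xi^R|\le|\E\xi|\). On its kernel the coefficients \(a(x),b(x)\) satisfy \(\p_e(\nu\cdot a)=\p_eb=0\) whenever \(e\perp\nu\). So \(b\) is constant, and \(a\) is a constant plus a constant multiple of \(x\). The kernel is therefore \(\{\xi_0^R:\xi_0\in\mathcal K\}\).

For a homogeneous first order operator with constant coefficients and finite dimensional kernel, the \(L^1(D)\) distance from a function to the kernel is at most a constant times the \(L^1(D)\) norm of its image \cite{Sm,BDG}. After subtracting an element of \(\mathcal K\), we thus have \(\int_D|\xi^R|\le C_0\int_D|\E\xi|\). By \eqref{lines} the same bound holds for \(\p_e(\xi-B\xi^R)\). Taking \(e\) parallel to each side of \(U\) in turn shows that \(\xi\) is within \(C_0\int_D|\E\xi|\) of a constant in \(L^1(U)\).
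\end{proof}

\subsection{Rigidity of the graph}

\begin{defn}
An integral current \(T\) is \emph{\textbf{admissible with multiplicity \(\theta\in\Z\)}} if \(\p T=\Gamma_\alpha+\theta\gamma_1\) for some \(|\alpha|\le1\), and \(\F_*(T)\le\pi+\eta(\mathfrak a+\delta)\).
\end{defn}

For the rest of this section \(T\) is admissible and \(S=\set T\). All estimates are uniform in \(T\), \(\alpha\) and \(\theta\). Since \(x_\#T=D_1\) and \(f_1\ge|\omega_0|\), the number \(E=\F_1(T)-\pi\) is non-negative, and
\begin{equation}\label{budget}
E/\eta+\F_2(T)\le\mathfrak a+\delta.
\end{equation}
Let \(T^+\) be the sum of \(T\) and the graph of \((u_\alpha,V_0)\) over \(D_2\setminus D_1\).

\begin{lem}\label{rigid}
There are a \(C_0\)-Lipschitz map \(\hat u:D_2\to\R^N\) and a Borel set \(S_1\subset S\) over \(D_1\) such that:
\begin{enumerate}[(a)]
\item on \(S_1\) we have \(u=\hat u(x)\) and \(\omega_0(\tau)\ne0\), and each point of \(S_1\) is the only point of \(S\) in its \(x\)-fiber and has multiplicity one;
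\item \(\int_{S\setminus S_1}|y\tau|+|D_1\setminus x(S_1)|\le C_0E\), and \(\int_{D_2}h(D\hat u)\le2E/\beta\);
\item \(\xi=\hat u-u_\alpha\) satisfies \(\sup|\xi|=o(1)\), and \(\int(|\xi|+|D\xi|^2)=O(\eta)\) on each compact subset of \(D_2\setminus\Lambda\).
\end{enumerate}
\end{lem}

\begin{proof}
Let \(m(x)\) be the number of points of \(S\) over \(x\). Then \(E=\int_S(f_1-|\omega_0|)+\int(m-1_{D_1})\), and both terms are non-negative. Let \(S_0\) consist of the points over \(D_1\cap\{m=1\}\) with \(0<c|y\tau|\le2|\omega_0(\tau)|\). Where this last condition fails, \(f_1-|\omega_0|\ge c|y\tau|/2\). So the first estimate in (b) holds for \(S_0\).

Apply Lemma \ref{height} to \(T^+\), with \(X=x\) and \(g\) each coordinate of \(u\). The height functions have variation at most \(C_0\,dx+\mu\), where \(\mu\) has mass at most \(C_0E\). Lipschitz truncation gives \(\hat u\), and a set \(S_1\subset S_0\) which satisfies (a) and the same estimate. Moreover \(\hat u=u_\alpha\) on \(D_2\setminus D_1\), outside a set of measure \(C_0E\). Almost everywhere on \(S_1\) we have \(f_1\ge|\omega_0|(1+\beta h(D\hat u))\). The exceptional sets add to \(\int h(D\hat u)\) at most \(E\) times a constant independent of \(\beta\). This proves (b).

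By \eqref{h1}, \(|\E\xi|+|D\xi|^2\le h(D\hat u)+\ell_{p,e}(\p_e\xi)\) almost everywhere. Let \(\Sigma\) be a circle in a chart and \(e\) its unit tangent. Integrating by parts along \(\Sigma\), we get for almost every radius
\begin{equation}\label{circle}
\int_\Sigma\big(|\E\xi|+|D\xi|^2\big)\le\int_\Sigma h(D\hat u)+C\int_\Sigma|\xi|,
\end{equation}
with \(C\) locally uniform in \(\Sigma\). Suppose \(\bar D(a,2b)\subset D_2\) lies in a chart, and put \(\iota(t)=\int_{\p D(a,t)}|\xi|\). Lemma \ref{linear}(a) and \eqref{circle} give \(\iota(t)\le C\int_{b/2}^t\iota+O(\eta)\) for \(b\le t\le2b\). By Gronwall's inequality,
\[ \int_{D(a,2b)}|\xi|\le C\int_{D(a,b)}|\xi|+O(\eta). \]
The set \(D_2\setminus\Lambda\) is connected, and \(\int|\xi|=O(\eta)\) on \(D_2\setminus D_1\). A chain of disks therefore gives the bound for \(|\xi|\) in (c), and \eqref{circle} gives the bound for \(|D\xi|^2\). Finally \(\sup|\xi|=o(1)\), because \(\xi\) is uniformly Lipschitz and \(\Lambda\) is nowhere dense.
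\end{proof}

The factor \(1/\sigma\) in the next lemma is what makes errors decrease.

\begin{lem}\label{contract}
For each \(j\) there are \(\alpha'=\psi_j\alpha+O(\eta)\) and a homothety of the \(y\)-space, within \(O(\eta)\) of \((x,u)\mapsto(\phi_jx,\lambda u)\), which takes the graph of \(u_{\alpha'}\) to the graph of a map \(u'\) with
\[ \int_{0.6}^{0.7}w(t)\int_{\phi_j(\p D_t)}|\hat u-u'|\ dt\le\frac{C_0E}{\sigma\beta}+o(\eta). \]
\end{lem}

\begin{proof}
Let \(U_t=\phi_j(\{t<|x|<0.9\})\). In each chart, \eqref{h2} gives \(w_p|\E\xi|\le h(D\hat u)+CQ(D\xi)\). If \(\varphi\) is a cutoff function supported in that chart, integration by parts and Lemma \ref{rigid}(c) give
\[ \Big|\int\varphi\,Q(D\xi)\Big|\le C\int_{\operatorname{spt}\varphi}|\xi||D\xi|=o(\eta), \]
since \(\int|\xi|^2=o(\eta)\) there. By a partition of unity,
\begin{equation}\label{weighted}
\int_{U_{0.6}}w_p|\E\xi|\le2E/\beta+o(\eta).
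\end{equation}

Choose \(\xi_0\) by Lemma \ref{linear}(b), on a fixed disk in \(U_{0.7}\). Lemma \ref{linear}(a) and Gronwall's inequality carry the resulting bound for \(\xi-\xi_0\) along chains of disks in \(U_{0.7}\) to the annulus \(\phi_j(\{0.8<|x|<0.85\})\). They then carry it inward along concentric circles. We obtain
\[ \int_{\phi_j(\p D_t)}|\xi-\xi_0|\le C_0\int_{U_t}|\E\xi|,\qquad0.6\le t\le0.7. \]
Multiply by \(w(t)\) and integrate. As \(\int_{0.6}^bw\le2w(b)/\sigma\) for \(0.6\le b\le0.9\), \eqref{weighted} yields the desired estimate with \(u_\alpha+\xi_0\) in place of \(u'\).

By Lemma \ref{rigid}(c), the coefficients of \(\xi_0\) are \(O(\eta)\). The corresponding homothety and change of \(\alpha\) give \(u'=u_\alpha+\xi_0+O(\eta^2)\) in \(C^1\) near \(\bar U_{0.6}\).
\end{proof}

\subsection{The pins are present}

For Borel \(S'\subset S\) put \(\Ar(S')=\int_{S'}|\pp\tau|\). Fix, after \(J\), an open set \(\Omega^*\) whose closure lies in \(D_1\) and avoids \(\Lambda\) and the centers of the vortices, such that the graph of \(V\) over \(D_1\setminus\Omega^*\) has area less than \(\rho\). The cores miss \(\Omega^*\), since \(r_0\) is chosen later.

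\begin{lem}\label{pins}
There are a Borel set \(S_2\subset S_1\) and a Lipschitz map \(g\), compactly supported in \(\Omega^*\), such that:
\begin{enumerate}[(a)]
\item \(v=V_1+g\) on \(S_2\), and \(\sup|g|+\|Dg\|_{L^2}\le\rho\);
\item \(\Ar(S_2)\ge\mathfrak a_0-C_*\rho\), and the graph of \(V_1+g\) over \(D_1\setminus x(S_2)\) has area at most \(C_*\rho\).
\end{enumerate}
Furthermore:
\begin{enumerate}[(a),start=3]
\item for each \(j\), and all \(t\in[0.6,0.7]\) outside a set of measure \(0.01\), the circle \(\phi_j(\p D_t)\) is at distance at least \(\lambda/(100J)\) from the support of \(V\), and there is \(\bar v\in\CC^2\) with
\[ |\bar v|\le\rho,\qquad\int_{S_1\cap\{x\in\phi_j(\p D_t)\}}\min\{|v-\bar v|,1\}\,|dy|\le\rho. \]
\end{enumerate}
\end{lem}

\begin{proof}
In this proof \(C'\) is independent of \(\kappa\) and of all later parameters. Fix a smooth domain \(\Omega\) with closure in \(D_2\setminus\Lambda\), which contains \(\bar\Omega^*\), the annuli \(U_j=\phi_j(\{0.6\le|x|\le0.7\})\), and a disk outside \(D_1\).

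\textbf{A height function for \(\tilde v\):} The map \(u_\alpha\) is an immersion outside \(\Lambda\). For \(y=(x,u)\) near its graph over \(\bar\Omega\), let \(X(y)\) be the point near \(x\) which minimizes \(|u-u_\alpha(X)|\). Locally, \(X\) depends only on \(u\). By a cutoff, extend \(X\) smoothly so that \(X=x\) on the whole graph, and also outside a small neighborhood of its part over \(\bar\Omega\). On that part, the components (iii) and (iv) give
\[ |dX|\le1/(\zeta\kappa),\qquad\text{and}\qquad\big|d|X-c_j|\big|\le1/(\zeta\kappa')\ \text{ over }U_j. \]
Let \(\chi_1(y)\in[0,1]\) be Lipschitz and equal to \(1\) near the graph. Take its support so close to the graph that there, wherever \(X\in\Omega\), the map \(X\) depends locally only on \(u\) and these bounds hold up to a factor \(2\).

Apply Lemma \ref{height} to \(T^+\), \(X\), and \(\chi_1\) times each real component of \(\tilde v\) truncated to \([-1,1]\). Call the resulting map \(\hat g\). Note that \(\tilde v=0\) on the added annulus, and that \(d\chi_1=0\) on \(S_1\) for small \(\eta\). By \eqref{budget} and Lemma \ref{rigid}(b),
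\begin{equation}\label{bv}
|D\hat g|(\Omega)\le C'/\kappa+o(1),\qquad\big|d|x-c_j|\wedge D\hat g\big|(U_j)\le C'/\kappa'+o(1).
\end{equation}

By Lemma \ref{rigid}(c), the map \(\Psi(x)=X(x,\hat u(x))\) tends to the identity uniformly and in \(W^{1,2}\). Hence \(\int_{\set T^+}|dX_1\wedge dX_2|=4\pi+o(1)\), and the points which share their \(X\)-fiber contribute only \(o(1)\) to this integral. Outside a subset of \(x(S_1)\) of measure \(o(1)\), therefore, \(\Psi\) is injective with Jacobian \(1+o(1)\), and \(\hat g\circ\Psi\) is the truncation of \(\tilde v\). For the same reason \(\hat g=0\) on \(D_2\setminus D_1\), outside a set of measure \(o(1)\).

\textbf{Proof of (a) and (b):} By \eqref{bv}, \(\hat g\) agrees with a \(C'\kappa^{-1/2}\)-Lipschitz map \(g_1\) on \(\Omega\), outside a set of measure \(C'\kappa^{-1/2}\). Since \(g_1\) vanishes somewhere, \(|g_1|\le C'\kappa^{-1/2}<1\). So on the part of \(S_1\) over \(\Omega^*\), apart from a set whose projection has measure at most \(C'\kappa^{-1/2}+o(1)\),
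\[ v=Lu+\tilde v=V_1+L\xi+g_1\circ\Psi. \]
Let \(g\) be \(L\xi+g_1\circ\Psi\) times a cutoff function, chosen before \(\kappa\), which is supported in \(\Omega^*\) and equals \(1\) on all but an arbitrarily small part of it. Let \(S_2\) be the part of \(S_1\) over \(\Omega^*\) on which \(v=V_1+g\). Then \(\sup|g|\), \(\|Dg\|_{L^2}\) and \(|\Omega^*\setminus x(S_2)|\) are as small as we wish. Since \(V_1=V\) is a fixed smooth map on \(\bar\Omega^*\), (a) and (b) follow.

\textbf{Proof of (c):} The distance condition excludes a set of \(t\) of measure at most \(0.005\). Over the other circles, on \(S_1\), we have \(v=\tilde v+o(1)\). There also \(|dy|\le(C'\kappa+|D\xi|)\,|dx|\), since the component (iv) is constant on these circles.

Lipschitz truncation at arbitrarily high levels shows that \(\hat g\circ\Psi-\hat g\to0\) in measure on \(U_j\). Let \(\bar v(t)\) be the mean of \(\hat g\) on the circle. By \eqref{bv} and Poincar\'e's inequality, \(\int|\bar v(t)|\,dt\le C'/\kappa+o(1)\) and \(\int_{U_j}|\hat g-\bar v|\le C'/\kappa'+o(1)\). So the integral in (c), integrated over the remaining \(t\) with \(|\bar v(t)|\le\rho\), is at most \(C'\kappa/\kappa'+o(1)\). Chebyshev's inequality finishes the proof.
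\end{proof}

\subsection{The telescope is present}

Let
\[ \cN=\{(x,u,v):|u|<2\rho,\ \operatorname{dist}((x,v),Y)<2\rho\}, \]
and let \(G\) be the graph of \(V_1+g\) over \(D_1\), as a current in \(\R^2\times\CC^2\).

\begin{lem}\label{telescope}
\(E\le2\delta\eta\), \(\ \Ar(S\setminus S_2)\le C_*\), and \(\ \Ar(S\setminus(S_2\cup\cN))\le2\delta\).
\end{lem}

\begin{proof}
By \eqref{budget} and Lemma \ref{pins}(b),
\begin{equation}\label{budget2}
E/\eta+\Ar(S\setminus S_2)+\int_S|du\wedge d\tilde v|\le\Ha^2(Y)+\delta+C_*\rho.
\end{equation}
So it suffices to show that \(\Ar(\cN\cap S\setminus S_2)\ge\Ha^2(Y)-3\delta/4\).

Choose, depending only on \(\delta\), a finite disjoint union \(Y'\) of closed pieces of the tubes, avoiding their ends and junctions, with \(\Ha^2(Y\setminus Y')<\delta/8\). For small \(\rho\), the normal tubular neighborhood of \(Y'\) of radius \(2\rho\) meets \(Y\) only in \(Y'\), and its projection \(\mathbf n\) onto \(Y'\) has Lipschitz constant as near to \(1\) as we wish. As \(l\) is chosen later, every pin in \(Y'\) occurs in \(\p G\).

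The set \(S\cap\{|u|>\rho\}\) misses \(S_1\). On it, \(|du\wedge dx|+|du\wedge dv|\) has integral at most \(C_*\), by \eqref{budget2} and Lemma \ref{rigid}(b). So for some \(a\in(\rho,2\rho)\), the image under \(\pp\) of the slice of \(T\) at \(|u|=a\) has size at most \(C_*/\rho\). Put \(T'=\pp_\#(T\res\{|u|<a\})-G\). The contribution of \(S_2\) cancels, so \(T'\) has size at most \(C_*\).

Restrict \(T'\) to the tubular neighborhood of \(Y'\) of a suitable radius in \((\rho,2\rho)\), and push it forward by \(\mathbf n\). We get an integer valued \(BV\) function \(m\) on \(Y'\). In the interior of \(Y'\), its boundary is the sum of the pins and of a current \(Z\) of size at most \(C_*/\rho\).

Consider a generic line \(\varphi=\text{const}\) in one piece of \(Y'\), and suppose it meets \(\set Z\) in \(i(\varphi)\) points. On each of the \(i(\varphi)+1\) remaining intervals, \(m\) is constant between pins and increases by one at each pin as we move inward. So it vanishes on at most one gap between pins in each interval. Integrating in \(\varphi\) gives \(\Ha^2(\{m=0\})\le C(Y')/(\rho J)\), which is less than \(\delta/8\) for large \(J\).

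The rest of \(Y'\) is covered by the images under \(\mathbf n\) of \(\pp(\cN\cap S\setminus S_2)\) and of a part of \(G\) with area at most \(C_*\rho\). The required bound follows.
\end{proof}

\section{Descent}\label{s5}

\subsection{From one scale to the next}

Say that \(T\) is \emph{\textbf{almost minimal}} if
\[ \F_*(T\res U)\le(1+\e_0)\,\F_*(T')+\e_0 \]
whenever \(U\) is the cylinder over a disk in \(D_{1/2}\) and \(T'\) is an integral current with \(\p T'=\p(T\res U)\).

\begin{prop}\label{descent}
Let \(T\) be admissible with multiplicity \(\theta\), and almost minimal. For each \(j\) there are a homothety \(H_j\) of \(\R^n\) and an admissible current \(T_j\), with multiplicity \(\theta_j\), such that:
\begin{enumerate}[(a)]
\item the ratio and translation part of \(H_j\) are within \(2\rho\) of those of \((x,u,v)\mapsto(\phi_jx,\lambda u,\lambda v)\);
\item \(T_j\) agrees with \((H_j^{-1})_\#T\) over \(D_{1/2}\);
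\item \(\theta_1\ge q(\theta+1)\), and the mass of \(T\) over \(D_{1/2}\) is at least \(\lambda^2\theta/2\);
\item the part of \(\set T\) over \(D_{1/2}\) and within distance \(2\) of the origin has area at least \(100\).
\end{enumerate}
\end{prop}

\begin{proof}
Fix \(j\), and take \(\alpha'\) and \(u'\) from Lemma \ref{contract}.

\textbf{The choice of a circle:} For \(t\in[0.6,0.7]\) let \(\mathsf C=\phi_j(\p D_t)\). Let \(U\) be the cylinder over \(\phi_j(D_t)\), and put \(Z=\p(T\res U)\) and \(\Sigma=S\cap\p U\). By the coarea formula, Chebyshev's inequality and Lemmas \ref{rigid}--\ref{telescope}, we can choose \(t\) so that \(Z\) is an integral cycle carried by \(\Sigma\), Lemma \ref{pins}(c) holds, and
\begin{gather}
\int_{\Sigma\setminus S_1}|dy|+\Ha^1(\mathsf C\setminus x(S_1))+\int_{\mathsf C}|D\xi|^2=O(\eta),\label{c1}\\
\int_\Sigma|dv|\le C_*,\qquad\int_{\Sigma\setminus\cN}|dv|\le C_*\delta,\label{c2}\\
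w(t)\int_{\mathsf C}|\hat u-u'|\le\frac{C_0\delta\eta}{\sigma\beta}+o(\eta).\label{c3}
\end{gather}
In \eqref{c2} we have used that \(v=g\) on \(S_2\) over the circles allowed by Lemma \ref{pins}(c).

Let \(H_j\) extend the homothety of Lemma \ref{contract}, with translation part \(\bar v\) in the \(v\)-direction. This gives (a). The cylinder \(\p U\) meets \(H_j(Y)\) in one round circle \(\gamma'\), on which \(y\) is constant. Every point of \(\Sigma\cap\cN\) is within \(C_*\rho\) of \(\gamma'\), and so has \(|v|\ge\lambda/2\).

\textbf{Simplifying the slice:} Let \(\Gamma'\) be the graph of \((\hat u,\bar v)\) over \(\mathsf C\). We claim that
\begin{equation}\label{R}
Z=\Gamma'+\theta'\gamma'+\p R,\qquad\F_*(R)\le C_*\eta\delta^2+o(\eta),
\end{equation}
for some \(\theta'\in\Z\) and some integral current \(R\) lying over the \(C_*\rho\)-neighborhood of \(\mathsf C\).

Decompose \(Z\) by Lemma \ref{pieces}. Some piece \(Z_0\) has non-zero degree over \(\mathsf C\). By Lemma \ref{rigid}(a), \(\Sigma_0\) then contains almost all of \(\Sigma\cap S_1\), and so it has a point with \(|v-\bar v|\le C_*\rho\). By \eqref{c2} and connectedness, \(\Sigma_0\) misses \(\cN\), and \(|v-\bar v|\le C_*\delta\) on it. Move \(v\) linearly to \(\bar v\), keeping \(y\) fixed. By \eqref{vertical}, the trace of this homotopy has \(f_*\)-size at most
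\[ C_*\eta\int_{\Sigma_0}|v-\bar v|\,(|dy|+|dv|)\le C_*\eta(\rho+\delta^2)+o(\eta). \]
By \eqref{c1}, the resulting cycle differs from \(\Gamma'\) by a cycle of size \(O(\eta)\). This bounds a current of size \(O(\eta^2)\).

The other pieces satisfy \(\sum_i\int_{\Sigma_i}|dy|=O(\eta)\). On each of them, move \(y\) linearly to its value at one point of \(\Sigma_i\), chosen in \(\cN\) if possible. Together the traces have \(\int|y\tau|=O(\eta^2)\) and area \(O(\eta)\). So their \(f_*\)-size is \(O(\eta^2)\).

If \(\Sigma_i\) misses \(\cN\), we now cone it off within its fiber. By \eqref{c2} these cones have total area at most \(C_*\delta^2\). If \(\Sigma_i\) meets \(\cN\), then by \eqref{c2} it now lies within \(C_*\delta\) of \(\gamma'\), and the points which were in \(\cN\) lie within \(C_*\rho\). Move each point linearly to the nearest point of \(\gamma'\). These traces have total area at most
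\[ C_*\rho\int_\Sigma|dv|+C_*\delta\int_{\Sigma\setminus\cN}|dv|\le C_*\delta^2, \]
and they end in a multiple of \(\gamma'\). On the cones and on these traces \(y\tau=0\), so \eqref{vertical} applies. The masses of all these currents are summable because those of the \(Z_i\) are. This proves \eqref{R}.

\textbf{A thin layer:} Let \(\theta_j\) be \(\theta'\) minus the number of pins \(\gamma_b\) with \(t<b<1\), and put \(M'=(H_j)_\#M_{\alpha',\theta_j}\). The boundary of \(M'\res U\) is the graph of \((u',\bar v)\) over \(\mathsf C\), plus \(\theta'\gamma'\).

Let \(\xi'=(\hat u-u')|_{\mathsf C}\), extended radially, and let \(\mu=\eta^{3/5}\). Obtain \(M''\) from \(M'\) by adding \(\psi=(1-\operatorname{dist}(x,\mathsf C)/\mu)_+\,\xi'\) to \(u'\) on the graph. Then \(\p M''=\p M'\) and \(\p(M''\res U)=\Gamma'+\theta'\gamma'\).

By \eqref{c1} and \eqref{c3}, both \(\|\xi'\|_1\) and \(\|d\xi'\|_2^2\) are \(O(\eta)\) on \(\mathsf C\). Nash's inequality on a circle, \(\|\xi'\|_2^2\le C\|\xi'\|_1^{4/3}\|d\xi'\|_2^{2/3}+C\|\xi'\|_1^2\), gives \(\|\xi'\|_2^2=O(\eta^{5/3})\). Hence
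\[ \int|D\psi|\le C_*\|\xi'\|_1+O(\mu\eta^{1/2}),\qquad\int|D\psi|^2=O(\eta^{5/3}/\mu+\mu\eta), \]
and both error terms are \(o(\eta)\). The layer has area \(o(1)\), so it changes \(\F_2\) by \(o(1)\). By Lemma \ref{upper} and \eqref{c3},
\begin{equation}\label{layer}
\F_*(M'')\le\F_*(M')+C_0\delta\eta/\sigma+o(\eta).
\end{equation}

\textbf{The new current:} Define \(T_j\) by
\[ (H_j)_\#T_j=T\res U-R+M''\res U^c. \]
Then \(\p T_j=\Gamma_{\alpha'}+\theta_j\gamma_1\), and (b) holds. Compare \(T\res U\) with \(M''\res U+R\), which has the same boundary. Almost minimality gives
\[ \F_*((H_j)_\#T_j)\le(1+\e_0)\big(\F_*(M'')+2\F_*(R)\big)+\e_0. \]
After rescaling, Lemma \ref{model}, \eqref{R} and \eqref{layer} yield
\[ \F_*(T_j)\le\pi+\eta\big(\mathfrak a+\delta/4+C_*\delta^2+C_0\delta/\sigma+o(1)\big)+C_*\e_0. \]
By the order \eqref{order} of our choices, \(T_j\) is admissible.

\textbf{The multiplicity:} Let \(j=1\). On the part of \(Y\) over the segment \([\lambda/2,1]e_1\), put \(\Theta=e^{iq\varphi}\) outside the junction and \(\Theta=e^{i\varphi}\) inside it. Near the junction \(\Theta=v_2/|v_2|\), so \(\Theta\) is Lipschitz. Put \(\Theta=1\) over the disks \(\phi_i(\bar D_3)\) with \(i\ge2\), and on \(\{0.6\lambda\le|x|\le0.7\lambda,\ |v|\le\lambda/4\}\). Extend \(\Theta\) to a \(C_*\)-Lipschitz map \(\R^2\times\CC^2\to\CC\).

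Consider the current \((\pp_\#T-G)\res U^c+\pp_\#R\). Its boundary consists of \(\theta\gamma_1-\theta'\gamma'\), the pins of \(G\) outside \(U\), and two curves over \(\mathsf C\) on which \(\Theta=1\). The image of this boundary under \(\Theta\) winds
\[ q(\theta+n_1)+n_2-\theta_1 \]
times around each point of \(D_{1/2}\subset\CC\). Here \(n_1\ge1\) and \(n_2\ge0\) count the pins over \((1/4,1)e_1\) and \((\lambda,1/4)e_1\).

On the other hand, the part of the current on which \(|\Theta|<1/2\) lies outside the \(2\rho\)-neighborhood of \(Y\). By Lemmas \ref{pins}(b) and \ref{telescope} and by \eqref{R}, its size is at most \(C_*\delta\). For small \(\delta\) its image cannot cover \(D_{1/2}\). The winding number is therefore zero, and \(\theta_1\ge q(\theta+1)\).

By \eqref{R}, the projection of \(T\res U-R\) to the first factor of \(\CC^2\) is \(\theta'\) times a disk of radius at least \(\lambda/2\). The projection of \(R\) has size at most \(C_*\delta\). So \(\M(T\res U)\ge\lambda^2|\theta'|/2\). If \(\theta\ge0\) then \(\theta'\ge\theta_1\ge\theta\), which completes (c).

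\textbf{The area:} The part of \(S_2\) over \(D_{1/2}\) lies within distance \(2\) of the origin, and its projection misses a subset of \(D_{1/2}\) of measure at most \(C_*\rho\). Its area is at least the integral of \(|D\hat u|\) over this projection. By Lemma \ref{rigid}(c), that is at least \(\zeta\kappa/2-o(1)\). This proves (d).
\end{proof}

\subsection{Proof of the main theorem}

Fix all the parameters \eqref{order}. We prove (a) and (b) for every \(f\) sufficiently close to \(f_*\) and every \(A\) sufficiently close to \(\Gamma_0\). This is enough: by Lemma \ref{analytic} and trigonometric approximation, these neighborhoods contain a real analytic elliptic \(f_0\) and a real analytic \(A_0\).

Let \(\mathfrak m\) be the infimum of \(f\)-size, and let \(T\) have boundary \(A\) and \(\F(T)\le\mathfrak m+\e'\). Let \(R_0\) be the thin annulus of the linear homotopy, with \(\p R_0=\Gamma_0-A\). Then \(\mathfrak m\le\F(M_{0,0}-R_0)\). By Lemma \ref{model}, if the neighborhoods and \(\e'\) are small, \(T+R_0\) is admissible with multiplicity \(0\). It agrees with \(T\) over \(D_{1/2}\).

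If \(\p T'=\p(T\res U)\), then \(T'+T\res U^c\) has boundary \(A\), so \(\F(T\res U)\le\F(T')+\e'\). For \(f\) close to \(f_*\) this gives
\[ \F_*(T\res U)\le(1+\e_0)\,\F_*(T')+2\e'. \]
Rescaling by a homothety changes only the last term. We may therefore iterate Proposition \ref{descent} along every word \(I\) with \(2\e'(2/\lambda)^{2|I|}\le\e_0\). We obtain homotheties \(H_I\), with ratios \(r_I\) between \((\lambda/2)^{|I|}\) and \((2\lambda)^{|I|}\), and admissible almost minimal currents \(T_I\) which agree with \((H_I^{-1})_\#T\) over \(D_{1/2}\).

For \(I=1\dots1\) of length \(i\ge1\), the multiplicity of \(T_I\) is at least \(q^i\). By Proposition \ref{descent}(c) and \eqref{geom},
\[ \M(T)\ge(\lambda/2)^{2i}\,\lambda^2q^i/2\ge2^{i-1}\lambda^2. \]
As \(\e'\to0\) we may take \(i\to\infty\). This proves (a).

Now let \(X_0\) be a minimizing surface. Lemma \ref{approx}, used in both directions, shows that \(\F(X_0)=\mathfrak m\). An integral current with boundary \(A\) supported in \(X_0\) would thus minimize size, contrary to (a).

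The same lemma provides a minimizing sequence \(T^i\) with \(\Ha^2(\set T^i\setminus X_0)\to0\). Pass to a subsequence along which the homotheties \(H^i_I\) converge, for every word \(I\), to limits \(H_I\) with ratios \(r_I\). Along each infinite word, \(H_I(0)\) converges to a point \(z\notin A\), and \(|z-H_I(0)|\le r_I\). By Proposition \ref{descent}(d), \(X_0\) has area at least \(100r_I^2>2\pi(3r_I)^2\) in the closed ball of radius \(3r_I\) about \(z\). So \(z\in X_0\), and the upper density there is at least \(2\).

By Proposition \ref{descent}(a), two infinite words whose longest common initial segment has length \(i\) give points at distance at least \(\lambda(\lambda/2)^i\). Give equal mass \(k^{-i}\) to each word of length \(i\). The mass distribution principle and \eqref{geom} show that the points \(z\) form a set of dimension at least \(\log k/\log(2/\lambda)>s\). This proves (b). \qed

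\end{document}
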